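\documentclass{amsart}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{que}[theorem]{Question}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\h{\mathfrak{h}}
\def\f{\mathfrak{f}}
\def\rr{\mathfrak{r}}
\def\vv{\mathfrak{v}}
\def\U{\mathcal{U}}
\def\E{\mathcal{E}}
\def\D{\mathcal{D}}
\def\OO{\mathcal{O}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\title{Irrational exponents in the $\ell^{q,p}$-cohomology of Carnot groups}
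\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Carnot groups whose critical exponents for $\ell^{q,1}$ cohomology fill an interval, and a Carnot group with a lattice whose critical exponent is not a computable number. The same groups give closed nilmanifolds with transcendental Novikov--Shubin invariants, contrary to the rationality conjecture of Lott and L\"uck.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{From Sobolev's exponent to critical exponents of forms}

Scaling dictates the exponent in Sobolev's inequality. On a Carnot group of homogeneous dimension $Q$, the inequality $\|u\|_q\le C\|du\|_p$ requires $\frac1p-\frac1q\ge\frac1Q$, and at large scale this is the right threshold. For primitives of closed $k$-forms, scaling says less. Rumin's differential is a sum of operators of different orders $j$, and each of them suggests its own threshold $j/Q$.

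When a single order occurs, it gives the answer. This is the case of abelian and Heisenberg groups. For them, the delicate exponent $p=1$ was settled by Baldi, Franchi and Pansu \cite{BFP} and by Pansu and Tripaldi \cite{PT}: below the top degree, $\ell^{q,1}$ cohomology vanishes exactly when $q\ge Q/(Q-j)$. Baldi and Rosa \cite{BR} have proved $L^1$ Poincar\'e inequalities on the Cartan group.

For a general Carnot group, Pansu and Rumin \cite{PR} read two integers $j_{\min}\le j_{\max}$ off the weights of the Lie algebra cohomology. They prove that $\ell^{q,p}H^k$ is nonzero if $\frac1p-\frac1q<j_{\min}/Q$, and zero if $\frac1p-\frac1q\ge j_{\max}/Q$ and $1<p,q<\infty$. This paper is about what can happen in between.

\subsection{$\ell^{q,p}$ cohomology}\label{definition}

Let $1\le p\le q\le\infty$. The $\ell^{q,p}$ cohomology of a Carnot group $G$ is defined from a triangulation of bounded geometry. We use only the following consequence of \cite[Theorem 3.3]{PR}, see also \cite[Section 1.2]{PT}. Let $W^{\infty,p}$ be the space of forms which lie in $L^p$ with all their left-invariant derivatives. Then $\ell^{q,p}H^k(G)=0$ if and only if every closed $k$-form in $W^{\infty,p}$ has a primitive in $W^{\infty,q}$. Norms refer to a left-invariant Riemannian metric, and we allow complex coefficients.

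The \emph{critical exponent} of $G$ in degree $k$ is
$$
q_c(G,k)=\inf\{q\,;\ \ell^{q,1}H^k(G)=0\}.
$$

\subsection{From weights to arbitrary exponents}

\begin{que}
Is $q_c(G,k)$ rational for every Carnot group $G$? Can it be computed from the Lie algebra of $G$?
\end{que}

Both answers are negative, already in degree $2$. A real number $\xi$ is \emph{lower semicomputable} if the set of rationals less than $\xi$ is recursively enumerable. Examples are $1$, $1/\sqrt2$ and $1/\pi$. Another is $\sum_{n\in S}4^{-n}$, where $S$ is a recursively enumerable set of positive integers which is not recursive. This last number is not computable.

\begin{theorem}\label{main}
Let $\xi\in(0,1]$ be lower semicomputable. There is a family $(G_a)_{a\ge a_0}$ of Carnot groups of step $12$, all of the same dimension and the same homogeneous dimension $Q$, with the following properties. If $a$ is rational, $G_a$ has a lattice. For every real $a\ge a_0$, set
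$$
\alpha(p)=\frac1{12}\Big(Q+\frac{3}{a+\xi+1-\frac1p}\Big).
$$
Then, for all $1\le p\le q\le\infty$,
$$
\ell^{q,p}H^2(G_a)=0\ \text{ if }\ \frac1p-\frac1q>\frac1{\alpha(p)},
\qquad
\ell^{q,p}H^2(G_a)\neq0\ \text{ if }\ \frac1p-\frac1q<\frac1{\alpha(p)}.
$$
\end{theorem}

In the plane $(\frac1p,\frac1q)$, the vanishing range is thus bounded by an arc of hyperbola. We do not decide what happens on the arc itself. For $p=1$, and with $\gamma=a+\xi$, the theorem gives
$$
q_c(G_a,2)=\frac{Q\gamma+3}{(Q-12)\gamma+3}.
$$
Letting $a$ vary, or taking $a$ rational and $\xi$ not computable, we get the following.

\begin{cor}
\begin{enumerate}
\item The critical exponents of Carnot groups of a certain fixed dimension fill an interval.
\item There is a Carnot group $G$ with a lattice such that no algorithm decides, given a rational number $q$, whether $\ell^{q,1}H^2(G)=0$. In particular, $q_c(G,2)$ is transcendental.
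\end{enumerate}
\end{cor}

So the formula of \cite{PT} has no algebraic, or even algorithmic, extension to all Carnot groups.

\subsection{Novikov--Shubin invariants}

Let $M$ be a closed Riemannian manifold. Let $\mathcal N(\lambda)$ be the von Neumann dimension of the spectral subspace of $d^*d$, acting on $L^2$ $(k-1)$-forms of the universal cover, for the interval $(0,\lambda^2]$. The Novikov--Shubin invariant
$$
\alpha_k(M)=\liminf_{\lambda\to0}\frac{\log\mathcal N(\lambda)}{\log\lambda}
$$
is a homotopy invariant, see \cite[Chapter 2]{Luck}. Lott and L\"uck conjectured that its finite values are positive rational numbers, \cite{LL}, \cite[Conjecture 2.82]{Luck}.

In full generality this is known to fail. Using wreath products, Grabowski and Vir\'ag disproved rationality (unpublished, see \cite{KV}) and Grabowski \cite{Gr} disproved positivity. Kotowski and Vir\'ag \cite{KV} disproved positivity for lattices in Sol. These examples start from a chosen element in the group ring of a group of exponential growth, and do not produce aspherical manifolds. For nilmanifolds, $\alpha_1$ is the degree of growth. Rumin \cite{Ru} bounds $\alpha_k$ for Carnot groups between two rational numbers, and computes it in many cases.

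\begin{que}
Are the Novikov--Shubin invariants of closed nilmanifolds rational?
\end{que}

\begin{theorem}\label{NS}
Let $G_a$ be as in Theorem \ref{main} and let $\Gamma$ be a lattice in $G_a$. Then
$$
\alpha_2(\Gamma\backslash G_a)=\frac1{12}\Big(Q+\frac{3}{a+\xi+\frac12}\Big).
$$
\end{theorem}

\begin{cor}
The second Novikov--Shubin invariant of a closed nilmanifold can be an irrational algebraic number, a transcendental number, or a number which is not computable.
\end{cor}

To our knowledge, no irrational value was known for a closed aspherical manifold, nor for a manifold with nilpotent fundamental group.

\subsection{Methods}

Irrational exponents come from an ordinary differential equation. The solutions of
$$
\psi'+\frac{\gamma x}{1+x^2}\,\psi=t\psi
$$
are the multiples of $(1+x^2)^{-\gamma/2}e^{tx}$. For small $t>0$, this function decays until $x$ is of order $1/t$, and then grows. Cutting it off there leaves an error of $L^p$ norm $t^{\gamma+1-1/p}$. So a \emph{coefficient} of the equation becomes an \emph{exponent}.

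Rumin \cite{Ru} showed that the differential of horizontal $1$-forms has one component for each defining relation of the Lie algebra. We choose a relation whose component is a variant of this equation. Its parameter $t$ is the frequency of a vector field $T$ of the second last layer. A form which is spread along $T$ must also be spread along the two central directions $[T,\g]$. This accounts for the number $3$ in Theorem \ref{main}. The main work is to prove that no other closed $2$-form does worse.

To reach irrational values of $\gamma$ with rational structure constants, we let $\gamma$ depend on the energy levels of some harmonic oscillators. A further relation forces these levels to solve a Diophantine equation. The device of inserting oscillators into a Diophantine polynomial appears in \cite{Kieu}. Computation was encoded in $L^2$-invariants, by other means and for other groups, by Grabowski \cite{Gr2}.

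\subsection{Organization of the paper}

Section \ref{groups} defines the groups. Section \ref{forms} builds primitives of closed $2$-forms from relations, one scale at a time. The differential equation is solved in section \ref{inverse}. The two halves of Theorem \ref{main} are proved in sections \ref{vanishing} and \ref{nonvanishing}, and Theorem \ref{NS} in section \ref{spectral}.

\section{The groups}\label{groups}

\subsection{A Diophantine equation}

Fix $\xi$ as in Theorem \ref{main}. Let $\OO$ be the set of $\ell$-tuples of positive odd integers. If $D$ is a polynomial, $\OO_D$ denotes its zero set in $\OO$.

\begin{lemma}
There are $\ell\ge2$ and an even polynomial $D\in\mathbb Z[m_1,\dots,m_\ell]$ of degree $4$ such that $\sup_{m\in\OO_D}m_1/m_2=\xi$.
\end{lemma}

\begin{proof}
The set of $(n_1,n_2)\in\N^2$ with $(2n_1+1)/(2n_2+1)<\xi$ is recursively enumerable. By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, it is the projection of the set of solutions in $\N^{\ell-1}$ of a polynomial system with integer coefficients. Naming products by new unknowns, we may assume that the equations have degree at most $2$. Substitute $n_i=(m_i-1)/2$, clear denominators, and use a last variable $m_\ell$ to turn the equations into quadratic forms $q_j$. Then $D=(m_\ell^2-1)^2+\sum q_j^2$ is as required, since ratios of odd integers are dense.
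\end{proof}

For $a>0$ and $m\in\OO_D$, we write
$$
\gamma_m=a+\frac{m_1}{m_2},\qquad c=a+\xi+1-\frac1p,\qquad \kappa=\frac1p-\frac1q .
$$
Thus $12\,\alpha(p)=Q+3/c$.

\subsection{Generators and relations}

Let $\h$ be the Heisenberg algebra with brackets
$$
[X,Y]=[A_1,B_1]=\dots=[A_\ell,B_\ell]=Z.
$$
Let $\mathfrak c$ have basis $C_0,\dots,C_{10},C_0',\dots,C_{10}',T$ and nonzero brackets
$$
[C_0,C_i]=C_{i+1},\qquad [C_0',C_i']=C_{i+1}'\qquad(1\le i\le10),\qquad\text{where } C_{11}=C'_{11}=T.
$$
Then $\n=\h\oplus\mathfrak c$ is a Carnot algebra, in which $Z$ and $T$ are central, of weights $2$ and $11$. In its enveloping algebra $\U(\n)$, set
$$
H=Z-Y^2,\qquad L_i=-(A_i^2+B_i^2),\qquad \D=\sum_\beta d_\beta\, L_1^{\beta_1}\cdots L_\ell^{\beta_\ell}\,(-Z^2)^{2-|\beta|/2},
$$
where $D=\sum d_\beta m^\beta$. Since $D$ is even, $\D$ is well defined. It has weight $8$.

Let $\mathfrak p$ be the Lie algebra obtained by freely adjoining to $\n$ two generators $V_1,V_2$ of weight $1$. The algebra $\U(\n)$ acts on $\mathfrak p$ by the adjoint action. Using this action, define
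\begin{align*}
r_1&=Z^2\cdot V_2-L_2H\cdot V_1,\\
r_2&=\D\cdot V_1,\\
r_3&=(Z^5X+T)\cdot V_2-Z^4Y(aL_2+L_1)\cdot V_1 .
\end{align*}
These elements have weights $5$, $9$ and $12$. Eliminating $V_2$ gives
\begin{equation}\label{P}
Z^2\cdot r_3=P\cdot V_1+(Z^5X+T)\cdot r_1,\qquad P=(Z^5X+T)L_2H-Z^6Y(aL_2+L_1).
\end{equation}

\begin{defin}
Let $\g$ be the quotient of $\mathfrak p$ by the ideal generated by $r_1,r_2,r_3$ and all elements of weight $13$. Let $G=G_a$ be the corresponding Carnot group.
\end{defin}

We have $\g=\vv\rtimes\n$, where $\vv$ is the ideal generated by $V_1$ and $V_2$. If $a$ is rational, $\g$ is defined over $\mathbb Q$, and $G$ has a lattice by Malcev's criterion. The elements
$$
U_1=[T,V_1],\qquad U_2=[T,V_2],\qquad U_3=(\ad C_0)^{11}V_1
$$
have weight $12$, so they are central. Also, $T$ commutes with $\n$ and with $[\g,\g]$.

\begin{lemma}\label{structure}
\begin{enumerate}
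\item The algebra $\n$ is defined by relations of weight at most $11$.
\item $U_1,U_2,U_3$ are linearly independent, and the dimensions of the layers of $\g$ do not depend on $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is the usual property of central products, see \cite{Young}. Impose only the relations of weight at most $11$. The layer of weight $11$ is then $\R T$. Every generator commutes with $C_0$ and $C_1$, or with $C_0'$ and $C_1'$, hence with $T$. So the layer of weight $12$ vanishes.

(2) Work modulo $[\vv,\vv]$, that is, in the free $\U(\n)$-module on $V_1,V_2$. It suffices to show that
$$
\lambda_1U_1+\lambda_2U_2+\lambda_3U_3+\lambda r_3\in\U(\n)r_1+\U(\n)r_2
$$
forces all four coefficients to vanish. Indeed, this also shows that $\g$ is the quotient of a fixed algebra by a line in its last layer.

The module is graded by the weight in $\h$. Taking the part of weight $0$ gives $\lambda_1=\lambda_3=0$ and $\lambda_2=-\lambda$. Now let $\mathfrak c$ act trivially, and $\h$ by the Schr\"odinger representation with $Z=i$. Let $m\in\OO_D$ and let $f$ be a smooth vector with $L_if=m_if$ for all $i$. The module map $V_1\mapsto Z^2f$, $V_2\mapsto L_2Hf$ kills $r_1$, $r_2$ and $U_2$. It sends $r_3$ to a nonzero multiple of $(XH-\gamma_mYZ)f$, which is not zero for suitable $f$. Hence $\lambda=0$.
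\end{proof}

We denote by $\E$ the set of generators $X,Y,A_i,B_i,C_0,C_1,C_0',C_1',V_1,V_2$. Elements of $\U(\g)$ are viewed as left-invariant differential operators. A \emph{word} is a product of elements of $\E$. The \emph{$V$-degree} of a word or of a bracket is its number of letters $V_1,V_2$.

Below, constants $C$ may depend on $a$, on $p$ and on test functions. Exponents denoted by $J$ may change from line to line, but they never depend on $a$ or $p$.

\section{Closed $2$-forms and relations}\label{forms}

\subsection{Evaluating a form on a relation}

This subsection is a version, in terms of Fox derivatives, of the description of Rumin's complex in degree $2$ given in \cite{Ru}.

Let $\f$ be the free Lie algebra on $\E$, let $A\mapsto\bar A$ be its projection to $\g$, and let $\rr$ be the kernel. A \emph{relation} is a homogeneous element of $\rr$. The ideal $\rr$ is generated by relations of weight at most $13$.

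A $1$-form $\phi$ defines a homomorphism from $\f$ to the semidirect product of $\g$ with the space of distributions on $G$, by $E\mapsto(\phi(E),E)$. Its first component $\phi\langle\cdot\rangle$ satisfies
$$
\phi\langle E\rangle=\phi(E),\qquad \phi\langle[A,B]\rangle=\bar A\,\phi\langle B\rangle-\bar B\,\phi\langle A\rangle .
$$
So if $A$ has weight $w$ and $V$-degree $e$, then
\begin{equation}\label{fox}
\phi\langle A\rangle=\sum_{E\in\E}W_E\,\phi(E),
\end{equation}
where $W_E$ is a combination of words of length $w-1$ and $V$-degree at most $e$. Fix a graded linear section $A\mapsto\tilde A$ of $\f\to\g$, and define a $1$-form by $\phi^\flat(A)=\phi\langle\tilde A\rangle$.

\begin{lemma}\label{flat}
Let $\omega=d\phi$. For $r\in\rr$, set $\omega[r]=\phi\langle r\rangle$, and set $\omega^\flat=d\phi^\flat$.
\begin{enumerate}
\item $\omega[r]$ and $\beta\omega:=\phi^\flat-\phi$ are given by left-invariant differential operators applied to $\omega$.
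\item $\omega\big[[A,r]\big]=\bar A\,\omega[r]$ and $\omega^\flat[r]=\omega[r]$.
\item Each component of $\omega^\flat$ is of the form $\omega[r]$. So it is a combination of derivatives of the $\omega[r]$, with $r$ in any generating set of $\rr$.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $b(A)=\phi\langle A\rangle-\phi(\bar A)$ vanishes on $\E$ and satisfies $b([A,B])=\bar Ab(B)-\bar Bb(A)+\omega(\bar A,\bar B)$. This gives (1) by induction. Assertion (2) holds because $\bar r=0$, and because $\phi$ and $\phi^\flat$ agree on $\E$. For (3), $\omega^\flat(A,B)=\omega[r]$ with $r=[\tilde A,\tilde B]-\widetilde{[A,B]}$.
\end{proof}

The operation $\flat$ commutes with the dilations $\delta_\rho$. If $r$ has weight $w$, then $(\delta_\rho^*\omega)[r]=\rho^w\,\omega[r]\circ\delta_\rho$.

\subsection{Primitives, one scale at a time}\label{scales}

Let $R_g$ denote right translation. For a function $f$, we write $R_gf(h)=f(hg)$. For a measure $\nu$, we write $R(\nu)=\int R_g\,d\nu(g)$. Fix $k_0\in C_c^\infty(G)$ of integral $1$ and set
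$$
S_\rho\omega=\int_G R_{\delta_\rho g}^*\,\omega\;k_0(g)\,dg .
$$
Integrating Cartan's formula along the paths $\rho\mapsto\delta_\rho g$ gives, for closed $\omega$,
$$
\omega-S_1\omega=dK_*\omega,\qquad S_\rho\omega-S_{2\rho}\omega=dK_\rho\omega,\qquad K_\rho=\delta_{1/\rho}^*K_1\delta_\rho^* .
$$
In left-invariant frames, $S_1$ and $K_1$ are matrices of operators $R(k)$ with $k\in C_c^\infty(G)$. The entries of $K_*$ are operators $R(\nu)$ with $\nu$ finite and compactly supported. With $\rho$ and $\rho_1$ ranging over $1,2,4,\dots$, we obtain
\begin{equation}\label{telescope}
\omega=d\Big(K_*\omega^\flat-\beta\omega+\sum_{\rho<\rho_1}K_\rho\omega^\flat\Big)+S_{\rho_1}\omega^\flat .
\end{equation}

Let $\omega\in W^{\infty,p}$ be a closed $2$-form. Fix a large order, and call $\omega$ \emph{normalized} if its derivatives up to that order have $L^p$ norm at most $1$. Given a normalized $\omega$ and a scale $\rho$, set
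$$
\Omega=\rho^{Q/p-13}\,\delta_\rho^*\omega .
$$
For a relation $r$ of weight $w\le13$,
\begin{equation}\label{sizes}
\|\Omega[r]\|_p\le C\rho^{w-13}.
\end{equation}
By Lemma \ref{flat} and integration by parts, the components of $K_1\Omega^\flat$ and $S_1\Omega^\flat$, and all their derivatives, are finite sums of terms $R(k)\Omega[r]$ with $r$ of weight at most $13$. Scale back. For every word $W$ of length $l\ge0$, applied componentwise,
\begin{equation}\label{scaleback}
\|WK_\rho\omega^\flat\|_q\le C\rho^{12-l-Q\kappa}\max\|R(k)\Omega[r]\|_q,
\qquad
\|S_\rho\omega^\flat\|_\infty\le C\rho^{11-Q/p}.
\end{equation}
The maximum is over finitely many pairs $(k,r)$, which depend only on $W$. It is bounded, by Young's inequality. This already gives vanishing for $\kappa>12/Q$. To do better, we must use the smallness of $\Omega[r_3]$.

\subsection{Regularity along $V_1$ and $V_2$}

\begin{lemma}\label{regular}
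Let $r$ be a relation of $V$-degree at most $2$. Then $\Omega[r]$ is a finite sum of terms $Wf$, where $W$ is a word of $V$-degree at most $2$, and where the horizontal derivatives of $f$ up to order $11$ have $L^p$ norm at most $C$.
\end{lemma}

\begin{proof}
We have $\Omega^\flat=S_1\Omega^\flat+d\psi$, with
$$
\psi=\rho^{Q/p-13}\,\delta_\rho^*\Big(K_*\omega^\flat+\sum_{\rho'<\rho}K_{\rho'}\omega^\flat\Big).
$$
Let $W'$ be a word of length $l\le11$ and let $E\in\E$. By \eqref{scaleback} with $q=p$,
$$
\|W'\psi(E)\|_p\le C\rho^{l-12}\Big(1+\sum_{\rho'<\rho}\rho'^{\,12-l}\Big)\le C.
$$
Now $\Omega[r]=(S_1\Omega^\flat)[r]+\psi\langle r\rangle$. All derivatives of the first term are bounded in $L^p$, and \eqref{fox} applies to the second.
\end{proof}

\section{Solving the differential equation}\label{inverse}

\subsection{Fourier multipliers}\label{multipliers}

Let $F_1,\dots,F_n$ be commuting, linearly independent elements of $\g$. For a function $\chi$ on $\R^n$, we write $\chi(F_1,\dots,F_n)$ for the corresponding Fourier multiplier along the abelian subgroup they generate. We normalize so that $F_j$ has symbol $i$ times the $j$-th variable.

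A \emph{bump of size $(s_1,\dots,s_n)$} is an operator $M=\chi(F_1/s_1,\dots,F_n/s_n)$, with $\chi$ in a bounded subset of $C_c^\infty(\R^n)$. It is \emph{sharp in $F_j$} if the $j$-th variable stays a fixed distance away from $0$ on the support of $\chi$. We shall use three rules.

\begin{itemize}
\item[(B1)] If $k\in C_c^\infty(G)$, then $|\int k\,Mf|\le C(s_1\cdots s_n)^{1/p}\|f\|_p$. The norm may be restricted to the cosets which meet the support of $k$. This is H\"older's inequality on each coset.
\item[(B2)] If $M$ is sharp in $F_j$ and $e\in\mathbb Z$, then $M=(F_j/s_j)^eM'$, where $M'$ is a bump of the same kind.
\item[(B3)] Let $M$ be a bump in $(T,U_1,U_2,U_3)$ of size $(v,u,u,\mu)$, and let $W$ be a word of $V$-degree $e$. Then $MW$ is a finite sum of terms $(u/v)^lW'M'$, where $0\le l\le e$, $W'\in\U(\g)$, and $M'$ is a bump of the same kind.
\end{itemize}

Rule (B3) follows from $R_gW=(\Ad_gW)R_g$ and $\Ad_{\exp sT}V_i=V_i+sU_i$. The symbol of $M'$ comes from that of $M$ by differentiating $l$ times in the first variable and multiplying by a monomial in the next two. In the same way, moving $W$ across a bump in $Z$ of size $\tau\le1$ costs a power of $1/\tau$ which depends only on $W$.

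\subsection{A left inverse for $P$ and $\D$}

Let $x:G\to\R$ be the homomorphism dual to $X$, and let $N_0$ be its kernel in $N=\exp\n$. For a measure $\nu$, set $\|\nu\|_n=\int(1+|g|)^n\,d|\nu|$, where $|g|$ is the Carnot--Carath\'eodory norm. Let $L=\sum L_i$ and $\frac1p+\frac1{p'}=1$.

\begin{lemma}\label{ode}
For each $n\in\N$ there are integers $n_1$ and $J$ such that the following holds if $a\ge n+2$. Let $\chi(Z/\tau)$ and $\chi'(T/v)$ be sharp bumps, and let $\lambda=v\tau^{-11/2}$. Then
$$
\chi(Z/\tau)\,\chi'(T/v)=L^{n_1}\Big(\int_\R R(\nu_x)R_{\exp xX}\,dx\;P+R(\nu)\,\D\Big),
$$
where $\nu_x$ and $\nu$ are measures on $N_0$ such that
\begin{align}
\big\|\,\|\nu_x\|_0\,\big\|_{L^{p'}(dx)}&\le C(\tau+\tau^{-1})^J(1+\lambda^{-1})^{c},\label{sharp}\\
\|\nu\|_n+\int(1+|x|)^n\|\nu_x\|_n\,dx&\le C(\tau+\tau^{-1})^J(1+\lambda^{-1})^{c+J}.\label{moments}
\end{align}
\end{lemma}

\begin{proof}
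A dilation reduces us to $\tau=1$ and $v=\lambda$. It accounts for the factor $(\tau+\tau^{-1})^J$. We may assume that $\chi$ and $\chi'$ are each supported in a half-line.

\emph{Energy levels.} Where $Z\neq0$, the joint spectrum of the operators $L_i/|Z|$ is $\OO$. The spectral projectors $\Pi_m$ commute with $X$, $Y$ and $T$. The convolution kernel of $\chi(Z)\Pi_m$, on the subgroup generated by the $A_i$ and $B_i$, is a constant times
$$
\int\chi(\zeta)\,|\zeta|^\ell e^{-iz\zeta}\prod_{i=1}^\ell\varphi_{m_i}(|\zeta|^{1/2}w_i)\,d\zeta,\qquad w_i\in\R^2,\ z\in\R,
$$
see \cite{Th}. The Laguerre function $\varphi_j$ is an eigenfunction of $-\Delta+|w|^2/4$ with eigenvalue $j$, and its $L^2$ norm does not depend on $j$. So its Schwartz seminorms grow polynomially with $j$. Hence the norm $\|\cdot\|_n$ of the kernel grows polynomially with $|m|=\sum m_i$. If $n_1$ is large, the series
$$
\chi(Z)=L^{n_1}\sum_{m\in\OO}|m|^{-n_1}|Z|^{-n_1}\chi(Z)\Pi_m
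$$
converges absolutely in that norm. It therefore suffices to invert $\D$ or $P$ on each level $m$, with uniform bounds.

On the level $m$, $\D=D(m)Z^4$. If $m\notin\OO_D$, then $|D(m)|\ge1$, and we divide by $\D$. These levels make up $\nu$.

\emph{The levels $m\in\OO_D$.} Write $\gamma=\gamma_m$. Let $i\eta$, $i\zeta$, $i\vartheta$ be the symbols of $Y$, $Z$, $T$. The symbol of $H$ is $h(\eta,\zeta)=\eta^2+i\zeta$, whose powers we define by the principal branch. The symbol of $TZ^{-5}$ is $\theta=\vartheta/\zeta^5$. On the support of $\chi(\zeta)\chi'(\vartheta/\lambda)$, it is real, has constant sign, and $|\theta|$ is comparable to $\lambda$. Since $[X,H]=-2YZ$, on the level $m$ we have
\begin{equation}\label{factor}
P=m_2|Z|Z^5\,H^{-\gamma/2}\,(X+\theta)\,H^{1+\gamma/2}.
\end{equation}
The inverse of $X+\theta$ is $\pm\int e^{x\theta}R_{\exp xX}\,dx$, the integral being taken over the half-line where $x\theta<0$. Conjugation by $R_{\exp xX}$ changes $\eta$ into $\eta+x\zeta$. So $P$ is inverted by $\int M_xR_{\exp xX}\,dx$, where $M_x$ has symbol
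$$
\pm\frac{\chi(\zeta)\chi'(\vartheta/\lambda)}{im_2|\zeta|\zeta^5}\;e^{-|x\theta|}\;h(\eta,\zeta)^{-1-\gamma/2}\;h(\eta+x\zeta,\zeta)^{\gamma/2}.
$$
Apply to it at most $n+2\le\gamma$ of the derivatives $\partial_\eta$, $\partial_\zeta$, $\lambda\partial_\vartheta$. Since $1+|\eta+x\zeta|\le C(1+|\eta|)(1+|x|)$, the result is bounded by
$$
C(1+|\eta|)^{-2}(1+|x|)^\gamma e^{-\lambda|x|/C}.
$$
By the Cauchy--Schwarz inequality and Plancherel's theorem, the kernel of $M_x$ satisfies
$$
\|M_x\|_0\le C(1+|x|)^\gamma e^{-\lambda|x|/C},\qquad
\|M_x\|_n\le C(1+\lambda^{-1})^n(1+|x|)^\gamma e^{-\lambda|x|/C}.
$$
The constants are uniform in $m$, because $a\le\gamma\le a+1$. Integrating in $x$ gives \eqref{sharp} and \eqref{moments}, since $\gamma+1/p'\le c$.
\end{proof}

\section{Vanishing above the critical curve}\label{vanishing}

In this section $1\le p\le Q$. We assume $a\ge a_0$, where $a_0$ is large in terms of $Q$ and of the exponents $J$. We fix a normalized closed $2$-form $\omega$ and a scale $\rho\ge2$. We define $\Omega$ as in section \ref{scales}, and set
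$$
t=\rho^{-1/c}.
$$

\begin{prop}\label{key}
For every $k\in C_c^\infty(G)$ and every relation $r$ of weight at most $13$,
$$
\|R(k)\Omega[r]\|_\infty\le C(\log\rho)^3\,t^{3/p}.
$$
\end{prop}

By left invariance, it suffices to bound $\int k\,\Omega[r]$. We shall cut $\Omega[r]$ into dyadic pieces by bumps in the commuting fields $Z,T,U_1,U_2,U_3$.

\begin{remark}\label{large}
All estimates are written for sizes at most $1$. For larger sizes, the same proofs give the same bounds multiplied by a fixed power of the largest size. By (B2) and integration by parts against $k$, one gains an arbitrary power of that size. So these pieces form convergent series which obey the stated bounds, and we do not mention them again.
\end{remark}

\subsection{Bianchi identities}

Call \emph{error} a finite sum of terms $We$, where $W$ is a word of length at most $J$ and $\|e\|_p\le C\rho^{-2}$. By \eqref{sizes}, $\Omega[r]$ is an error if $r$ has weight at most $J$ and lies in the ideal generated by the relations of weight at most $11$. By Lemma \ref{structure}, the relations of $\n$ lie in that ideal. So up to errors we may evaluate $\Omega$ on the kernel of $\mathfrak p\to\g$, and compute in $\mathfrak p$. Set
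$$
F=\Omega[Z^6\cdot V_1].
$$

\begin{lemma}\label{bianchi}
\begin{enumerate}
\item $\D F$ and $PF-Z^8\Omega[r_3]$ are errors.
\item If $r$ is a relation of weight at most $13$, then $Z^{104}\Omega[r]-W_rF$ is an error, for some combination $W_r$ of words of length at most $J$ and $V$-degree at most $12$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Z$ is central in $\U(\n)$, (1) follows by applying $Z^6$ to $r_2$ and to \eqref{P}.

For (2), the image of $r$ in $\mathfrak p$ is a combination of brackets with at most $13$ entries, each in $\U(\n)\cdot V_1$ or $\U(\n)\cdot V_2$. Expand $Z^{104}\cdot r$ by Leibniz' rule. In each term, some entry lies in $\U(\n)Z^8\cdot V_i$. As $Z^8\cdot V_2=L_2HZ^6\cdot V_1+Z^6\cdot r_1$, each term lies in the ideal generated by $Z^6\cdot V_1$ and $r_1$. Conclude with Lemma \ref{flat}.
\end{proof}

\subsection{Frequencies along $T$}

\begin{lemma}\label{Tfreq}
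Let $r$ be a relation of weight at most $13$. Let $M$ be a bump in $(T,U_1,U_2,U_3)$ of size $(v,u,u,\mu)$, sharp in $T$, with $v\ge t$. Then
$$
\Big|\int k\,M\Omega[r]\Big|\le C\log\rho\;(vu^2\mu)^{1/p}\Big(1+\frac uv\Big)^{12}\Big(\frac tv\Big)^{18}.
$$
\end{lemma}

\begin{proof}
Set $b=(vu^2\mu)^{1/p}$ and $\tau_0=t^{18Q}$. Write the identity as a bump in $Z$ of size $\tau_0$, plus sharp bumps $\chi(Z/\tau)$ with $\tau=2\tau_0,4\tau_0,\dots$. By (B1), the first piece contributes at most $Cb\,\tau_0^{1/p}\le Cb\,t^{18}$.

Consider the piece of size $\tau$. By (B2) and Lemma \ref{bianchi},
$$
M\chi(Z/\tau)\Omega[r]=\tau^{-104}M\tilde\chi(Z/\tau)\,(W_rF+\text{error}).
$$
Move all differential operators to the left by (B3), and then onto $k$. By (B1), the error contributes at most $Cb\,(t\tau)^{-J}\rho^{-2}$. The rest is bounded by finitely many terms
$$
C\tau^{-J}\Big(1+\frac uv\Big)^{12}|I|,\qquad I=\int k'\,M'\chi_1(Z/\tau)F,
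$$
where $k'$, $M'$ and $\chi_1$ are of the same kind as $k$, $M$ and $\chi$.

Choose a sharp bump $\chi'(T/v)$ with $M'=M'\chi'(T/v)$, and apply Lemma \ref{ode}. By Lemma \ref{bianchi}, $I$ is the sum of a main term, coming from $Z^8\Omega[r_3]$, and of terms coming from errors. The operator $L^{n_1}$, and the operator $Z^8$ of the main term, commute with what stands to their left. We move them onto $k'$.

For the main term, let $\Sigma_{x_0}$ be the slab $\{|x-x_0|\le C\}\subset G$, with $C$ such that $\Sigma_0$ contains the support of $k$. The translations which occur in $M'$ and in $R(\nu_x)$ preserve slabs. By (B1), H\"older's inequality in $x$, \eqref{sharp} and \eqref{sizes}, the main term is at most
$$
Cb\int\|\nu_x\|_0\,\|\Omega[r_3]\|_{L^p(\Sigma_x)}\,dx
\le Cb\,\tau^{-J}\Big(1+\frac\tau v\Big)^c\rho^{-1}.
$$

For an error $We$, move $W$ to the left using $R_gW=(\Ad_gW)R_g$, and then (B3). The coefficients of $\Ad_gW$ are $O((1+|g|)^n)$ for some $n$ which does not depend on $a$. We use this $n$ in Lemma \ref{ode}. By \eqref{moments}, these terms are at most $Cb\,(t\tau)^{-J}v^{-c}\rho^{-2}$.

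Recall that $\rho^{-1}=t^c\le v^c$. Altogether, the piece of size $\tau$ contributes at most
$$
Cb\Big(1+\frac uv\Big)^{12}\Big(\tau^{c-J}\Big(\frac tv\Big)^c+t^c(t\tau)^{-J}\Big).
$$
Take $a_0\ge18+J(1+18Q)$. Since $c\ge a_0$ and $\tau_0\le\tau\le1$, the last factor is at most $2(t/v)^{18}$. There are $O(\log\rho)$ values of $\tau$.
\end{proof}

\subsection{Frequencies along the center}

\begin{proof}[Proof of Proposition \ref{key}]
Take a dyadic partition of the identity into bumps $M_0$ in $(U_1,U_2,U_3)$, of sizes $(u,u,\mu)$ with $u=t,2t,4t,\dots$ and $\mu=t^3,2t^3,4t^3,\dots$. We arrange that $M_0$ is sharp in $U_1$ or in $U_2$ if $u>t$, and sharp in $U_3$ if $\mu>t^3$. There are $O((\log\rho)^2)$ pieces with $u,\mu\le1$. We claim that
\begin{align}
\Big|\int k\,M_0\Omega[r]\Big|&\le C\log\rho\;(u^3\mu)^{1/p}&&\text{for every piece},\label{first}\\
\Big|\int k\,M_0\Omega[r]\Big|&\le C\log\rho\;(u^3\mu)^{1/p}\,\frac{t^3}{u^3\mu}&&\text{if }u>t\text{ and }\mu>t^3.\label{second}
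\end{align}
Use \eqref{first} if $u^3\mu\le t^3$, and \eqref{second} otherwise. In both cases the bound is at most $C\log\rho\;t^{3/p}$. So the claim implies the proposition.

\emph{Proof of \eqref{first}.} Split further into a bump in $T$ of size $u$, and sharp bumps of sizes $v=2u,4u,\dots$. Apply (B1) to the former and Lemma \ref{Tfreq} to the latter.

\emph{Proof of \eqref{second}.} For $E\in\E$, let $r_E=[\tilde U_3,E]$, where $\tilde U_3=(\ad C_0)^{11}V_1\in\f$. This is a relation of weight $13$ and $V$-degree at most $2$. The derivation $\ad\tilde U_3$ maps $\f$ into the ideal generated by the $r_E$. Hence $U_3\Omega[r]$ is a combination of derivatives of the $\Omega[r_E]$. The operator $M_0$ commutes with all left-invariant fields, and it is sharp in $U_3$. By (B2), it therefore suffices to prove that, for every test function $k$,
\begin{equation}\label{third}
\Big|\int k\,M_0\Omega[r_E]\Big|\le C\log\rho\;(u^3\mu)^{1/p}\,\varepsilon^6,\qquad\text{where }\varepsilon=\sqrt{t/u}.
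\end{equation}

Let $v_0=\sqrt{tu}$, so that $t/v_0=v_0/u=\varepsilon$. Choose $\Theta\in C_c^\infty(\R)$ whose eighth derivative $\Theta^{(8)}$ equals $1$ on $[-1,1]$. The multiplier $1-\Theta^{(8)}(T/v_0)$ is a sum of sharp bumps of sizes $v=v_0,2v_0,\dots$. By Lemma \ref{Tfreq}, it contributes at most
$$
C\log\rho\;(u^3\mu)^{1/p}\,\varepsilon^{-12}\,\varepsilon^{18}.
$$

It remains to treat $M_0\Theta^{(8)}(T/v_0)\Omega[r_E]$. Write $\Omega[r_E]$ as a sum of terms $Wf$, as in Lemma \ref{regular}, and move $W$ onto $k$ by (B3). We are left with integrals
$$
\varepsilon^{-l}\int k'\,M_0'\,\Theta^{(8+l)}(T/v_0)f,\qquad l\le2,
$$
where $M_0'$ is sharp in $U_j$, for $j=1$ or $j=2$. For any function $\Psi\in C_c^\infty(\R)$,
$$
[V_j,\Psi(T/v_0)]=\frac{iU_j}{v_0}\,\Psi'(T/v_0).
$$
Together with (B2), this gives
$$
M_0'\,\Theta^{(8+l)}(T/v_0)=\varepsilon^8M_0''\,(\ad V_j)^8\big(\Theta^{(l)}(T/v_0)\big).
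$$
Expand the commutator. The factors $V_j$ on the left go onto $k'$. Those on the right fall on $f$, which has $11$ derivatives in $L^p$. By (B1), each integral above is at most $C\varepsilon^{8-l}(v_0u^2\mu)^{1/p}$. This proves \eqref{third}.
\end{proof}

\subsection{Summing over scales}

Interpolate between Proposition \ref{key} and the bound $\|R(k)\Omega[r]\|_p\le C$. For all $q\ge p$, we get
$$
\|R(k)\Omega[r]\|_q\le C(\log\rho)^3\,t^{3\kappa}.
$$
By \eqref{scaleback}, for every word $W$ and every scale $\rho$,
\begin{equation}\label{final}
\|WK_\rho\omega^\flat\|_q\le C(1+\log\rho)^3\,\rho^{12-\kappa(Q+3/c)}=C(1+\log\rho)^3\,\rho^{12(1-\kappa\alpha(p))}.
\end{equation}

\begin{proof}[Proof of the first half of Theorem \ref{main}]
Assume that $\kappa\alpha(p)>1$. Then $\frac1p\ge\kappa>\frac{12}{Q+3/c}>\frac{11}{Q}$. So this section applies, and $S_\rho\omega^\flat$ tends to $0$ uniformly, by \eqref{scaleback}. By \eqref{final}, the series $\sum K_\rho\omega^\flat$ converges in $W^{\infty,q}$. The forms $K_*\omega^\flat$ and $\beta\omega$ lie in $W^{\infty,p}\subset W^{\infty,q}$. Thus \eqref{telescope} provides a primitive of $\omega$ in $W^{\infty,q}$.
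\end{proof}

\section{Nonvanishing below the critical curve}\label{nonvanishing}

Here $1\le p\le q\le\infty$ and $a\ge200$. Fix $m\in\OO_D$, and write $\gamma=\gamma_m$ and $c_m=\gamma+1-1/p$. The parameter $t$ tends to $0$, and constants do not depend on it.

\subsection{An approximate solution on $N$}

The group $N_0$ is the product of three factors: the line $\exp\R Y$, the Heisenberg group generated by the $A_i$ and $B_i$, and $\exp\mathfrak c$. Use exponential coordinates $(y',s)$ on the last factor, $s$ being the coordinate along $T$. Let $f_0$ be the product of three nonzero Schwartz functions on these factors:
\begin{itemize}
\item one with Fourier transform supported in $\eta\in[-1,1]$;
\item one in the range of $\Pi_m$, with central frequencies $\zeta\in[1,2]$;
\item $f_1(y',ts)$, where $f_1$ has frequencies in $[1,2]$ in its last variable.
\end{itemize}
Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. Define $f$ on $N$ by
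$$
f(n_0\exp xX)=\chi(tx)\,(M_xf_0)(n_0),
$$
where $M_x$ is the multiplier on $N_0$ with symbol
$$
h(\eta+x\zeta,\zeta)^{-1-\gamma/2}\,e^{-x\vartheta/\zeta^5}.
$$
In these coordinates, $X=\partial_x$ and $Y$ has symbol $i(\eta+x\zeta)$. We have $\D f=0$. By \eqref{factor},
$$
Pf(n_0\exp xX)=t\chi'(tx)\,(M'_xf_0)(n_0),
$$
where $M_x'$ has symbol
$$
im_2\zeta^6\,h(\eta+x\zeta,\zeta)^{-\gamma/2}\,e^{-x\vartheta/\zeta^5}.
$$
For $|x|\le2/t$, near the spectrum of $f_0$, both symbols are $O((1+|x|)^{-\gamma})$, with all their derivatives $\partial_\eta$, $\partial_\zeta$, $t\partial_\vartheta$. Hence $(1+|x|)^\gamma M_xf_0$ and $(1+|x|)^\gamma M'_xf_0$ are bounded in the Schwartz space, once $s$ is replaced with the variable $ts$.

\subsection{Extension to $G$}

Choose linear coordinates $(z',z_1,z_2)$ on $\vv$, with $z_1,z_2$ along $U_1,U_2$. Let $\varphi(\exp z)=\varphi_0(z',tz_1,tz_2)$, where $\varphi_0\neq0$ is smooth and compactly supported. Define
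$$
\tilde f(gn)=\varphi(g)f(n),\qquad g\in\exp\vv,\ n\in N .
$$

\begin{lemma}\label{example}
For every word $W$ of length $l$, and every $p\in[1,\infty]$,
$$
\|W\tilde f\|_p\le Ct^{-3/p}\,t^{-12\max(l-16,0)},\qquad
\|WP\tilde f\|_p\le Ct^{-3/p}\,t^{c_m-12l}.
$$
Moreover, $\|\tilde f\|_2^2\ge t^{-3}/C$.
\end{lemma}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, we may replace $W$ with $F_1\cdots F_jW'$, where $F_i\in\vv$ and $W'\in\U(\n)$ has weight at most $l-j$. Then
$$
W\tilde f(gn)=(\Ad_nF_1\cdots\Ad_nF_j\,\varphi)(g)\;W'f(n).
$$
Each $\Ad_nF_i$ is a polynomial of degree at most $11$ in the coordinates of $n$. The coordinate $s$ appears only as a coefficient of $U_1$ and $U_2$. Left-invariant derivatives of $\varphi$ are bounded, and each derivative along $U_1$ or $U_2$ gains a factor $t$. Therefore
$$
|W\tilde f|\le C(1+|x|)^{12l-\gamma}\Phi,\qquad |WP\tilde f|\le C\,t^{1+\gamma-12l}\,\Phi,
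$$
where $\Phi$ is a rapidly decreasing function of $ts$, $tz_1$, $tz_2$ and the remaining coordinates other than $x$. Both functions vanish for $|x|\ge2/t$. Integrating, and using $\gamma\ge12\cdot16+2$, gives the upper bounds.

For $|x|\le1$, the symbol of $M_x$ is bounded below on the spectrum of $f_0$. This gives the lower bound.
\end{proof}

\subsection{Closed forms with large primitives}

\begin{prop}\label{counter}
Assume that $\kappa\alpha(p)<1$. There is a family of $2$-forms $\omega_t$, each the differential of a Schwartz $1$-form, which is bounded in $W^{\infty,p}$ and satisfies
$$
\inf\{\|\psi\|_q\,;\ d\psi=\omega_t\}\longrightarrow\infty\qquad\text{as }t\to0.
$$
\end{prop}

\begin{proof}
Since $\sup_m c_m=c$, we can choose $m\in\OO_D$ such that $\kappa(Q+3/c_m)<12$. Let $\phi$ be the horizontal $1$-form with
$$
\phi(V_1)=Z^2\tilde f,\qquad\phi(V_2)=L_2H\tilde f,
$$
and with $\phi(E)=0$ for the other generators. Let $\Omega=d\phi^\flat$. Then $\Omega[r]=0$ for the relations of $\n$ and for $r_1$ and $r_2$, while $\Omega[r_3]=P\tilde f$. If $r$ has weight $13$, then by \eqref{fox}, $\Omega[r]$ is a combination of the $W\tilde f$ with $W$ of length $16$. These relations generate $\rr$.

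Set $\rho=t^{-c_m}$ and
$$
\omega_t=t^{3/p}\rho^{13-Q/p}\,\delta_{1/\rho}^*\Omega .
$$
For $W$ of length $l$ and $r$ of weight $w$ in our generating set, Lemma \ref{example} gives
$$
\|W\omega_t[r]\|_p=t^{3/p}\rho^{13-w-l}\|W\Omega[r]\|_p\le C(\rho\,t^{12})^{-l}\le C .
$$
Since $\omega_t=\omega_t^\flat$, Lemma \ref{flat} shows that $\omega_t$ is bounded in $W^{\infty,p}$.

Let $\phi'\in L^q$ be any primitive of $\Omega$, and let $\phi'_H$ be its horizontal part. By \eqref{fox},
$$
Z^8\tilde f=\Omega[Z^6\cdot V_1]=\sum_E W_E\,\phi'(E),
$$
with $W_E$ of weight $12$. The frequencies of $\tilde f$ along $Z$ lie in $[1,2]$. Take the scalar product with $\tilde f$, and apply Lemma \ref{example} with the exponent $q'$ conjugate to $q$:
$$
t^{-3}/C\le|\langle Z^8\tilde f,\tilde f\rangle|\le Ct^{-3/q'}\|\phi'_H\|_q .
$$
Thus $\|\phi'_H\|_q\ge t^{-3/q}/C$. After rescaling, every primitive $\psi$ of $\omega_t$ satisfies
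$$
\|\psi\|_q\ge t^{3\kappa}\rho^{12-Q\kappa}/C=\rho^{12-\kappa(Q+3/c_m)}/C,
$$
which tends to infinity.
\end{proof}

\begin{proof}[Proof of the second half of Theorem \ref{main}]
Suppose that $\ell^{q,p}H^2(G)=0$. Taking primitives defines a linear map from the Fr\'echet space of closed $2$-forms in $W^{\infty,p}$ to the Banach space of $L^q$ $1$-forms modulo closed ones. Its graph is closed, so it is continuous. If $\kappa\alpha(p)<1$, this contradicts Proposition \ref{counter}.
\end{proof}

\section{Spectral density}\label{spectral}

We now prove Theorem \ref{NS}. Let $p=2$ and $\alpha=\alpha(2)$. Note that $\alpha>2$.

For a bounded left-invariant operator $B$ between spaces of $L^2$ forms, let $\|B\|_{HS}=\tr(B^*B)^{1/2}$, where $\tr$ is the von Neumann trace per unit volume. This is the $L^2$ norm of the convolution kernel of $B$. It is therefore comparable to the norm of $B$ from $L^2$ to $L^\infty$. Let $E_\lambda$ be the spectral projector of $d^*d$ on $1$-forms for the interval $(\lambda^2/4,\lambda^2]$. Up to the factor $\mathrm{vol}(\Gamma\backslash G)$, we have $\mathcal N(\lambda)=\sum_{j\ge0}\tr E_{2^{-j}\lambda}$.

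\subsection{Upper bound on the density}

Let $\lambda$ be small, and let $E=E_\lambda$. By elliptic regularity, $\tr E$ is finite, and $dE\phi/(C\lambda)$ is normalized whenever $\|\phi\|_2\le1$. The operator $B=E(d^*d)^{-1}d^*$ satisfies $Bd=E$ and $\|B\|_{HS}<\infty$. Apply $B$ to \eqref{telescope}, with $\omega=dE\phi$, and take traces. This gives
$$
\tr E=\tr\big(E(K_*\flat-\beta)dE\big)+\sum_{\rho<\rho_1}\tr(EK_\rho\flat\,dE)+\tr(BS_{\rho_1}\flat\,dE),
$$
where $\flat$ denotes the operator $\omega\mapsto\omega^\flat$. By \eqref{scaleback}, the last term tends to $0$ as $\rho_1\to\infty$.

By \eqref{scaleback} with $q=2$, the first term and the terms with $\rho<\rho_0$ add up to at most $C\lambda\rho_0^{12}\tr E$. Choose $\rho_0$ comparable to $\lambda^{-1/12}$, so that this is at most $\frac12\tr E$. For the remaining terms, use \eqref{final} with $q=\infty$. For every $\varepsilon>0$,
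$$
\tfrac12\tr E\le(\tr E)^{1/2}\sum_{\rho\ge\rho_0}\|K_\rho\flat\,dE\|_{HS}
\le C(\tr E)^{1/2}\,\lambda\,\rho_0^{12-6\alpha+\varepsilon}.
$$
Hence $\tr E_\lambda\le C\lambda^{\alpha-\varepsilon/6}$. It follows that $\alpha_2(\Gamma\backslash G)\ge\alpha$.

\subsection{Lower bound on the density}

Suppose that $\mathcal N(\lambda)\le C\lambda^{\alpha'}$ for $\lambda\le1$, with $\alpha'>\alpha$. Choose $q$ such that $1/\alpha'<\kappa<1/\alpha$. We deduce a Sobolev inequality; this is an elementary case of \cite{Ru2}.

The norm of $E_\lambda$ is at most $1$ on $L^2$, and at most $C\lambda^{\alpha'/2}$ from $L^2$ to $L^\infty$. So it is at most $C\lambda^{\alpha'\kappa}$ from $L^2$ to $L^q$. Let $\omega$ be the differential of a Schwartz $1$-form $\phi$. Let $E'$ be the spectral projector of $d^*d$ for $(1,\infty)$. Then
$$
\psi=E'\phi+\sum_{j\ge0}E_{2^{-j}}\phi
$$
is a primitive of $\omega$. By elliptic regularity, $\|E'\phi\|_q$ is bounded by a Sobolev norm of $\omega$. Moreover,
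$$
\sum_{j\ge0}\|E_{2^{-j}}\phi\|_q\le C\sum_{j\ge0}2^{-j(\alpha'\kappa-1)}\|\omega\|_2\le C\|\omega\|_2 .
$$
This contradicts Proposition \ref{counter}. Therefore $\alpha_2(\Gamma\backslash G)\le\alpha$, and Theorem \ref{NS} is proved. \qed

\end{document}
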